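\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cL}{\mathcal{L}}

\title{The sum of $d$ small-bias generators does not fool\\ polynomials of degree $d=O(\log n)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a counterexample to the Bogdanov--Viola generator for polynomials of logarithmic degree. Viola proved in 2008 that the xor of $d$ independent $\eps$-biased distributions fools degree-$d$ polynomials over $\F_2$ with error $16\eps^{1/2^{d-1}}$. Whether the exponential loss is an artifact of the analysis has remained open. We show that it is not. In particular, we obtain small-bias distributions
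\begin{itemize}
\item with bias $2^{-\Omega(n/\log^2 n)}$, such that a polynomial of degree $d=O(\log n)$ distinguishes the xor of $d$ copies from uniform with advantage $0.99$;
\item with arbitrarily small bias $\eps$, such that the error for a fixed large degree $d$ is at least $\eps^{2^{-\Omega(d)}}$. This matches Viola's theorem up to the constant in the top exponent.
\end{itemize}
Both results hold even for $(1+\Omega(1))d$ copies. They hold for a textbook small-bias generator with optimal seed length, the one given by dual BCH codes.

Our main tool is that the product of $k$ elements of $\F_{2^L}$ has probabilistic degree at most $k/2$ over $\F_2$, even when $L$ is exponential in $k$.
\end{abstract}

\section{Introduction}

A distribution $D$ on $\F_2^n$ is \emph{$\eps$-biased} if $|\E[(-1)^{\langle a,D\rangle}]|\le\eps$ for every nonzero $a\in\F_2^n$. Such distributions can be sampled from $O(\log(n/\eps))$ random bits \cite{NN93,AGHP92}, and they are a building block of many pseudorandom generators. For background see \cite{HH23}. This paper is about using them to fool low-degree polynomials over $\F_2$.

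\begin{definition}
The \emph{advantage} of a polynomial $p\colon\F_2^n\to\F_2$ on a distribution $X$ is
\[
\bigl|\E[(-1)^{p(X)}]-\E[(-1)^{p(U)}]\bigr|,
\]
where $U$ is uniform. We say that $X$ \emph{fools degree $d$ with error $\delta$} if every polynomial of degree at most $d$ has advantage at most $\delta$ on $X$.
\end{definition}

We write $D^{+t}$ for the sum, that is the bit-wise xor, of $t$ independent copies of $D$. Logarithms are in base $2$. In each statement $c$ is a small positive absolute constant, which may change from one statement to the next.

Small-bias distributions fool degree $1$, but they need not fool degree $2$. Bogdanov and Viola \cite{BV10} proposed to fool degree $d$ by summing $d$ of them, and proved that this works for $d\le3$. Lovett \cite{Lov09} handled every constant degree using $2^d$ copies. Viola then showed that $d$ copies are enough.

\begin{theorem}[\cite{Vio09}]\label{thm:viola}
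If $D$ is $\eps$-biased, then $D^{+d}$ fools degree $d$ with error $16\eps^{1/2^{d-1}}$.
\end{theorem}

The proof takes a square root of the error each time the degree goes up by one. So constant error calls for bias $2^{-2^{\Omega(d)}}$, and the seed length is exponential in $d$. For $d\ge\log n$ the theorem applies only to distributions that are already statistically close to uniform. It has been unclear whether this reflects the generator or only its analysis; see \cite{Vio22,HH23} for discussions of the large-degree regime.

\begin{question}\label{q:main}
Does the sum of $d$ independent $\eps$-biased distributions fool degree $d$ with constant error for some $\eps=2^{-2^{o(d)}}$? In particular, does it keep working when $d$ is much larger than $\log n$?
\end{question}

\paragraph{Earlier counterexamples.}
It is known that fewer than $d$ copies do not suffice. Bogdanov and Viola \cite{BV10} showed this by counting. Lovett and Tzur \cite{LT09} gave an explicit distribution with exponentially small bias, and an explicit nearly balanced polynomial of degree $d$ that vanishes on every sum of $d-1$ samples. Theirs is the closest earlier result to ours.

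No example of this kind exists for $d$ copies. The support of a distribution with bias less than $1$ is not contained in an affine hyperplane. Hence, in suitable affine coordinates, the support of $D^{+d}$ contains a Hamming ball of radius $d$, and no nonzero polynomial of degree $d$ vanishes on such a ball.

Limitations of sums of small-bias distributions for other classes of tests were proved in \cite{MZ09,BDVY13,LV17}. Derksen, Ivanov, Lee, and Viola \cite{DILV24} gave counterexamples to the related paradigm of small bias plus noise. They also showed that their symmetric distributions cannot give counterexamples to the xor paradigm, and left the power of that paradigm open.

\paragraph{Correlation bounds.}
For a long time there was a good reason not to expect a positive answer to Question~\ref{q:main} soon: it would imply correlation bounds against polynomials of degree above $\log n$ that no one could prove. Such bounds were recently obtained by Chattopadhyay, Hatami, Lee, Lovett, Tal, and Viola \cite{CHLLTV26}. They also construct, by a different route, generators with seed length polynomial in $d$ and $\log n$. One could now hope that the simple generator of \cite{BV10} works for large degree as well.

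\subsection{Our results}

We answer Question~\ref{q:main} in the negative. Doubly exponentially small bias is necessary, even if one allows a constant fraction more copies.

\begin{theorem}\label{thm:main}
There is $c>0$ such that the following holds for every $d\ge1/c$, every $\eps\in[2^{-2^{cd}},1/2]$, and every $n\ge d^2\log(d/\eps)/c$. There is an $\eps$-biased distribution $D$ on $\F_2^n$ such that, for every $t\le(1+c)d$, some polynomial of degree at most $d$ has advantage at least $0.99$ on $D^{+t}$.
\end{theorem}

Theorems~\ref{thm:viola} and~\ref{thm:main} together locate the threshold. Bias $\eps$ guarantees that $d$ copies fool degree $d$ up to $d=\Theta(\log\log(1/\eps))$, and not beyond. Taking $d=\lceil(\log n)/c\rceil$ and $\eps=d\,2^{-cn/d^2}$ gives the statement in the title.

\begin{corollary}
For every large $n$ there are $d=O(\log n)$ and a $2^{-\Omega(n/\log^2n)}$-biased distribution $D$ on $\F_2^n$ such that some polynomial of degree at most $d$ has advantage at least $0.99$ on $D^{+d}$.
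\end{corollary}

\paragraph{A standard generator.}
One might hope to avoid the counterexample by starting from a natural small-bias generator. But the counterexample is one. We identify $\F_{2^L}$ with $\F_2^L$ using any basis.

\begin{definition}
The \emph{dual BCH distribution} $D_{N,L}$ on $NL$ bits is
\[
(\alpha,\alpha^3,\alpha^5,\dots,\alpha^{2N-1}),\qquad\text{for uniform }\alpha\in\F_{2^L}.
\]
\end{definition}

Its bias is at most $2N2^{-L/2}$ (Fact~\ref{fact:weil}). So it achieves bias $\eps$ on $n$ bits with the optimal seed length $L=O(\log(n/\eps))$.

\begin{theorem}\label{thm:bch}
There is $c>0$ such that for all $d\ge1/c$, $N\ge16d^2$, $L\ge1$, and $t\le(1+c)d$, some polynomial of degree at most $d$ has advantage at least
\[
1-L\,2^{-cd}-2d\,2^{-L}
\]
on $D_{N,L}^{+t}$.
\end{theorem}

For example, with bias $1/\mathrm{poly}(n)$ we have $L=\Theta(\log n)$, and the generator fails already at degree $O(\log\log n)$.

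\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:bch}]
Let $c_0$ be the constant in Theorem~\ref{thm:bch}. Set $N:=16d^2$ and $L:=\lceil2\log(2N/\eps)\rceil$. Then $D_{N,L}$ is $\eps$-biased, and $2d\,2^{-L}\le0.005$. The assumption on $\eps$ gives $L\le2^{cd+1}+4\log d+11$. If $c$ is small enough and $d\ge1/c$, then $L\,2^{-c_0d}\le0.005$ and $NL\le n$. Append $n-NL$ independent uniform bits. This does not increase the bias, and the polynomial can ignore the new bits.
\end{proof}

\paragraph{Constant degree.}
Theorem~\ref{thm:viola} is most often used with $d$ fixed and $\eps$ tending to $0$. The exponential loss is present in that regime too.

\begin{theorem}\label{thm:exponent}
There is $c>0$ such that for every $d\ge1/c$ there are arbitrarily small $\eps>0$ and $\eps$-biased distributions $D$ with the following property. For every $t\le(1+c)d$, some polynomial of degree at most $d$ has advantage at least $\eps^{2^{-cd}}$ on $D^{+t}$.
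\end{theorem}

So the best exponent of $\eps$ in Theorem~\ref{thm:viola} is $2^{-\Theta(d)}$. The distributions are again dual BCH.

\paragraph{More copies.}
Our constant $c$ is tiny, and our results do not rule out sums of substantially more than $d$ copies. We do not know whether $2d$ copies, or $\mathrm{poly}(d)$ copies, of every $2^{-\mathrm{poly}(d)}$-biased distribution fool degree $d$.

\subsection{Iterated products}

A function between vector spaces over $\F_2$ has \emph{degree} at most $d$ if each output bit is a polynomial of degree at most $d$ in the input bits. Multiplication in $\F_{2^L}$ is bilinear, so degrees add under it. Squaring and the trace $\Tr\colon\F_{2^L}\to\F_2$ are linear.

Following Razborov \cite{Raz87}, a \emph{probabilistic polynomial} for $f$ with degree $d$ and error $\delta$ is a random function $\tilde f$ of degree at most $d$ such that $\Pr[\tilde f(x)\ne f(x)]\le\delta$ for every $x$. Our results come from the next theorem.

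\begin{theorem}\label{thm:product}
There is $b>0$ such that for all $k\ge1/b$ and $L\ge1$, the product of $k$ elements of $\F_{2^L}$ has a probabilistic polynomial with degree $k/2$ and error $L\,2^{-bk}$.
\end{theorem}

For $L=1$ this is trivial, since a product of $k$ bits is an And. That Ands of many bits are easy is also what makes the exponential loss real for the multiparty communication complexity of generalized inner product \cite{Gro94}. But small fields only give us distributions with large bias. Over a large field the product is nearly uniformly distributed, and Theorem~\ref{thm:product} says that its degree can be lowered all the same.

We use the theorem as follows. We start from a polynomial of degree $K$ over $\F_{2^L}$ that vanishes on all sums of fewer than $K$ samples. It is chosen so that its terms of highest degree can be grouped into a small number of long products. We replace these products by probabilistic polynomials. The degree drops to $(1-\Omega(1))K$, and the polynomial still vanishes on almost all sums of samples.

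The proof of Theorem~\ref{thm:product} builds on known ideas. Computing iterated products by passing to small fields and taking discrete logarithms goes back to Beame, Cook, and Hoover \cite{BCH86}, and was used in characteristic two by Healy and Viola \cite{HV06}. To add the logarithms we use the probabilistic polynomials of Alman and Williams \cite{AW15}. Combining these directly loses polylogarithmic factors in the exponent of the error. We avoid this loss by a recursion that takes discrete logarithms only in a field of constant size. For Theorem~\ref{thm:exponent} we also use the multiplication method of Chudnovsky and Chudnovsky \cite{CC88}.

We prove Theorem~\ref{thm:product} in Section~\ref{sec:product}. The letter $b$ always denotes its constant.

\section{Sums of dual BCH distributions do not fool polynomials}\label{sec:bch}

In this section we prove Theorem~\ref{thm:bch}. Let $\F:=\F_{2^L}$. We first recall the bound on the bias.

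\begin{fact}\label{fact:weil}
$D_{N,L}$ is $(2N2^{-L/2})$-biased.
\end{fact}

\begin{proof}
A nonzero linear test of the output equals $\Tr(h(\alpha))$ for a polynomial $h\in\F[x]$ of odd degree $e\le2N-1$. For such $h$, Weil's bound \cite[Theorem 5.38]{LN97} states that $|\sum_{\alpha\in\F}(-1)^{\Tr(h(\alpha))}|\le(e-1)2^{L/2}$.
\end{proof}

Our tests will be random and $\F$-valued. They can be made deterministic and Boolean at no cost.

\begin{claim}\label{claim:boolean}
Let $Q\colon\F_2^n\to\F$ be a random function of degree at most $d$, and let $X$ be a distribution independent of $Q$. Some polynomial of degree at most $d$ has advantage at least $\Pr[Q(X)=0]-\Pr[Q(U)=0]$ on $X$.
\end{claim}

\begin{proof}
Let $p(x):=\Tr(z\,Q(x))$ for a uniform $z\in\F$. For every $x$ we have $\E_p[(-1)^{p(x)}]=\Pr[Q(x)=0]$. The claim follows by averaging over $p$.
\end{proof}

\subsection{A polynomial that vanishes on sums}

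\begin{definition}
Take variables $m_i$ for $i\in[K]$, and $M_{ij}$ for $1\le i<j\le K$. The \emph{matching polynomial} is
\[
P_K(m,M):=\sum_{\mu}\ \prod_{\{i,j\}\in\mu}M_{ij}\prod_{i\text{ not covered by }\mu}m_i,
\]
where $\mu$ ranges over all matchings of the complete graph on $[K]$, including the empty one.
\end{definition}

This is a nonconstant polynomial of total degree $K$. By the Schwartz--Zippel lemma, for uniform $(m,M)$ over $\F$,
\begin{equation}\label{eq:sz}
\Pr[P_K(m,M)=w]\le K2^{-L}\qquad\text{for every }w\in\F.
\end{equation}

For $v\in\F^K$, let $\nu(v)$ be the point with $m_i=v_i$ and $M_{ij}=v_iv_j$. The next lemma is the characteristic-two case of the classical multilinear Newton identity.

\begin{lemma}\label{lem:vanish}
If $t<K$, then $P_K(\nu(v^{1})+\dots+\nu(v^{t}))=0$ for all $v^1,\dots,v^t\in\F^K$.
\end{lemma}

\begin{proof}
Substitute $m_i=\sum_{s}v^s_i$ and $M_{ij}=\sum_sv^s_iv^s_j$, and expand. The term of a matching $\mu$ becomes the sum of $\prod_{i\in[K]}v_i^{f(i)}$ over the functions $f\colon[K]\to[t]$ that are constant on every edge of $\mu$. So the value of $P_K$ is
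\[
\sum_{f\colon[K]\to[t]}\ \Bigl(\prod_{s\in[t]}I(|f^{-1}(s)|)\Bigr)\prod_{i\in[K]}v_i^{f(i)},
\]
where $I(r)$ is the number of matchings on $r$ points.

Matchings correspond to permutations that are their own inverse. The other permutations come in inverse pairs, so $I(r)\equiv r!\pmod2$. Thus $I(r)$ is even for $r\ge2$. Since $t<K$, every $f$ has a fiber of size at least $2$, and every coefficient is zero in $\F$.
\end{proof}

Next we find the points $\nu(v)$ inside the dual BCH distribution.

\begin{claim}\label{claim:embed}
Let $K\ge4$ and $N\ge9K^2$. There is a surjective $\F_2$-linear map $\phi\colon\F^N\to\F^{K+\binom K2}$ that sends every point in the support of $D_{N,L}$ to a point of the form $\nu(v)$.
\end{claim}

\begin{proof}
We use the Sidon set of Erd\H{o}s and Tur\'an \cite{ET41}. Take a prime $r\in[K,2K]$, and set $s_i:=2ri+(i^2\bmod r)$ for $i\in[K]$. From $s_i+s_j$ one recovers $i+j$ and $(i^2+j^2)\bmod r$. As $r$ is odd, one then recovers $ij\bmod r$, and hence $\{i,j\}$. So the sums $s_i+s_j$ with $i\le j$ are distinct. They are less than $2(2rK+r)\le9K^2$.

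Write a point of $\F^N$ as $(y_0,\dots,y_{N-1})$, and define $\phi$ by
\[
m_i:=y_{2s_i},\qquad M_{ij}:=(y_{s_i+s_j})^2.
\]
These use distinct coordinates, and squaring is a linear bijection. So $\phi$ is linear and surjective. On the support of $D_{N,L}$ we have $y_e=\alpha^{2e+1}$. There $m_i=\alpha^{4s_i+1}$ and $M_{ij}=\alpha^{4s_i+4s_j+2}=m_im_j$.
\end{proof}

\subsection{Lowering its degree}

\begin{lemma}\label{lem:lower}
There is a constant $\gamma\in(0,1/4]$ such that for all $K\ge1/b$ and $L\ge1$, the function $P_K$ over $\F_{2^L}$ has a probabilistic polynomial with degree $(1-\gamma)K$ and error $L\,2^{-bK/2}$.
\end{lemma}

\begin{proof}
Choose $\gamma\in(0,1/4]$ with $H(2\gamma)\le b/2$, where $H$ is the binary entropy function. Group the matchings by the set $J$ of points that they cover:
\[
P_K(m,M)=\sum_{J\subseteq[K],\ |J|\text{ even}}Q_J(M)\prod_{i\notin J}m_i.
\]
Here $Q_J$ is a sum over the perfect matchings of $J$, and has degree at most $|J|/2$.

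If $|J|>2\gamma K$, the term of $J$ has degree at most $K-|J|/2\le(1-\gamma)K$. We keep it as it is.

If $|J|\le2\gamma K$, we view $\prod_{i\notin J}m_i$ as a product of $K$ elements, some of them fixed to $1$. We replace it by the probabilistic polynomial from Theorem~\ref{thm:product}. The term now has degree at most $\gamma K+K/2\le(1-\gamma)K$.

There are at most $2^{H(2\gamma)K}\le2^{bK/2}$ sets of the second kind, and each replacement errs with probability at most $L\,2^{-bK}$. A union bound finishes the proof.
\end{proof}

Given a large $d$, in this section and the next we set
\[
K:=\lfloor d/(1-\gamma)\rfloor.
\]
Then $(1-\gamma)K\le d$ and $(1+\gamma/2)d<K\le4d/3$. In particular $9K^2\le16d^2$. We take $c\le\gamma/2$, so that $t<K$.

\begin{proof}[Proof of Theorem~\ref{thm:bch}]
Let $\phi$ be the map from Claim~\ref{claim:embed}. Let $\tilde P$ be the probabilistic polynomial from Lemma~\ref{lem:lower}, whose error is $\delta:=L\,2^{-bK/2}$. Then $Q:=\tilde P\circ\phi$ has degree at most $d$.

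Since $\phi$ is linear, $\phi(D_{N,L}^{+t})$ is always a sum of $t$ points of the form $\nu(v)$. By Lemma~\ref{lem:vanish},
\[
\Pr[Q(D_{N,L}^{+t})=0]\ge1-\delta.
\]
Since $\phi$ is surjective, $\phi(U)$ is uniform. By \eqref{eq:sz},
\[
\Pr[Q(U)=0]\le K2^{-L}+\delta.
\]
Claim~\ref{claim:boolean} gives advantage at least $1-2\delta-K2^{-L}$. Finally, $K\le2d$, and $2\delta\le L\,2^{-cd}$ when $c\le b/4$ and $d\ge1/c$.
\end{proof}

\section{The error for constant degree}\label{sec:exponent}

Here we prove Theorem~\ref{thm:exponent}. Now $d$ is fixed and $L$ tends to infinity, so the error bound in Lemma~\ref{lem:lower} exceeds $1$. We will instead split the computation of $P_K$ into $O(KL)$ computations over a small field and approximate these independently. The probability that all of them are correct is small, but it is much larger than the bias.

\begin{definition}
Let $\F$ and $\F'$ be finite fields of characteristic two. A \emph{$k$-reduction of length $R$} from $\F$ to $\F'$ consists of $\F_2$-linear maps $A_u\colon\F\to\F'$ and $B_u\colon\F'\to\F$, for $u\in[R]$, such that
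\[
x_1\cdots x_j=\sum_{u\in[R]}B_u\bigl(A_u(x_1)\cdots A_u(x_j)\bigr)
\]
for all $1\le j\le k$ and $x_1,\dots,x_j\in\F$.
\end{definition}

We need reductions whose length is linear in $L$. We get them as in \cite{CC88}, from three standard facts about function fields over $\F_q$.
\begin{enumerate}
\item If $q$ is a square, there are function fields with genus $g\to\infty$ and $(\sqrt q-1-o(1))g$ rational places \cite{GS95}.
\item A function field of genus $g$ has a place of degree $4g+3$ \cite[Corollary 5.2.10]{Sti09}.
\item If $\deg G\ge2g-1$, the Riemann--Roch space $\cL(G)$ has dimension $\deg G+1-g$ \cite[Theorem 1.5.17]{Sti09}.
\end{enumerate}

\begin{lemma}\label{lem:ag}
For every $K\ge2$ there is a power of two $q\le256K^2$ such that, for infinitely many $L$, there is a $K$-reduction of length at most $2KL$ from $\F_{2^L}$ to $\F_q$.
\end{lemma}

\begin{proof}
Let $q$ be the least power of $4$ that is at least $64K^2$. Take a function field over $\F_q$ with genus $g\ge4$ and at least $7Kg$ rational places. By the first fact, $g$ can be arbitrarily large. Let $\mathfrak q$ be a place of degree $r:=4g+3$. Its residue field is $\F_{2^L}$ with $L=r\log q$.

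Let $\mathfrak p_0$ be a rational place, and set $G:=(6g+2)\mathfrak p_0$ and $R:=K\deg G+1$. Then $R\le2KL$. Also $R+1\le7Kg$, so we can pick further distinct rational places $\mathfrak p_1,\dots,\mathfrak p_R$.

Evaluation at $\mathfrak q$ maps $\cL(G)$ to $\F_{2^L}$ with kernel $\cL(G-\mathfrak q)$. Since $\deg(G-\mathfrak q)=2g-1$, the kernel has codimension $r$ over $\F_q$, and so the map is onto. Let $x\mapsto f_x$ be a linear right inverse, and set $A_u(x):=f_x(\mathfrak p_u)$.

For $j\le K$, the product $f_{x_1}\cdots f_{x_j}$ lies in $\cL(KG)$. Since $R>\deg(KG)$, the evaluation map $\cL(KG)\to\F_q^R$ at $\mathfrak p_1,\dots,\mathfrak p_R$ is injective. Compose a linear left inverse of it with evaluation at $\mathfrak q$. The result is a linear map $\F_q^R\to\F_{2^L}$, and we let $B_u$ be its restriction to coordinate $u$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exponent}]
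Let $K$ be as in Section~\ref{sec:bch} and let $N:=16d^2$. Take $q$, a large $L$, and a reduction of length $R\le2KL$ from Lemma~\ref{lem:ag}. Let $D:=D_{N,L}$ and $\eps:=2^{-L/3}$. By Fact~\ref{fact:weil}, $D$ is $\eps$-biased when $L$ is large.

Write $x=(m,M)$, and apply $A_u$ to $x$ coordinate by coordinate. The polynomial $P_K$ is a sum of monomials with coefficient $1$ and degree between $1$ and $K$. Hence
\[
P_K(x)=\sum_{u\in[R]}B_u\bigl(P_K(A_u(x))\bigr).
\]
Let $\tilde P_1,\dots,\tilde P_R$ be independent probabilistic polynomials for $P_K$ over $\F_q$, given by Lemma~\ref{lem:lower}. Each has degree at most $d$ and error $\delta:=(\log q)\,2^{-bK/2}$. Define
\[
\tilde P(x):=\sum_{u\in[R]}B_u\bigl(\tilde P_u(A_u(x))\bigr),\qquad Q:=\tilde P\circ\phi,
\]
with $\phi$ from Claim~\ref{claim:embed}. Then $Q$ has degree at most $d$. Let $\theta:=4Kq\delta$. Since $q\le256K^2$, for large $d$ we have $\theta\le2^{-bK/4}\le1/4$.

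First consider $D^{+t}$. If no $\tilde P_u$ errs, then $Q$ is zero by Lemma~\ref{lem:vanish}. So
\[
\Pr[Q(D^{+t})=0]\ge(1-\delta)^R\ge2^{-2\delta R}\ge2^{-\theta L}.
\]

Now consider the uniform distribution. For $S\subseteq[R]$, let $V_S:=\sum_{u\in S}B_u(\F_q)$, a set of size at most $q^{|S|}$. Fix $x$. The probability that $S$ is the set of indices at which $\tilde P_u$ errs is at most $\delta^{|S|}$. When this happens, $\tilde P(x)=0$ implies $P_K(x)\in V_S$. Averaging over a uniform $x$ and using \eqref{eq:sz}, we get
\begin{align*}
\Pr[Q(U)=0]
&\le\sum_{S\subseteq[R]}\delta^{|S|}\Pr_x[P_K(x)\in V_S]\\
&\le(1+\delta q)^R\,K2^{-L}
\le2^{2\delta qR}\,K2^{-L}
\le K2^{-(1-\theta)L}.
\end{align*}

By Claim~\ref{claim:boolean}, some polynomial of degree at most $d$ has advantage at least $2^{-\theta L}-K2^{-3L/4}$. For large $L$ this is at least $2^{-2\theta L}=\eps^{6\theta}$. Finally, $6\theta\le2^{-cd}$ when $c$ is small enough and $d\ge1/c$.
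\end{proof}

\section{Probabilistic polynomials for iterated products}\label{sec:product}

In this section we prove Theorem~\ref{thm:product}. Write $\Pi_{k,\ell}$ for the product of $k$ elements of $\F_{2^\ell}$. We alternate between two steps: we pass to a smaller field, and we cut the product in half. When both the field and the number of factors have constant size, we take discrete logarithms.

The first step is polynomial interpolation.

\begin{claim}\label{claim:rs}
If $2^{\ell'}\ge k\ell$, there is a $k$-reduction of length $k\ell$ from $\F_{2^\ell}$ to $\F_{2^{\ell'}}$.
\end{claim}

\begin{proof}
Write $\F_{2^\ell}=\F_2[z]/(h)$, and represent its elements by polynomials of degree less than $\ell$. Let the maps $A_u$ be the evaluations at $k\ell$ distinct points of $\F_{2^{\ell'}}$. A product of at most $k$ representatives has degree less than $k\ell$. On such polynomials the joint evaluation map is linear and injective. Compose a linear left inverse with reduction modulo $h$, and let $B_u$ be the restriction of this map to coordinate $u$.
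\end{proof}

\subsection{Small fields}

We use the following theorem of Alman and Williams.

\begin{lemma}[\cite{AW15}]\label{lem:aw}
For every $\eta\in(0,1/4)$, every symmetric Boolean function on $k$ bits has a probabilistic polynomial over $\F_2$ with degree $O(\sqrt{k\log(1/\eta)})$ and error $\eta$.
\end{lemma}

\begin{claim}\label{claim:base}
Let $k$ be a large enough power of two, and let $\ell:=2\log k$. Then $\Pi_{k,\ell}$ has a probabilistic polynomial with degree $k/48$ and error $k^{-48}$.
\end{claim}

\begin{proof}
Fix a generator $\omega$ of the multiplicative group of $\F_{2^\ell}$. To a field element $x$ we associate $\ell+1$ bits. The bit $\beta_0(x)$ indicates whether $x=0$. The bits $\beta_1(x),\dots,\beta_\ell(x)$ are the binary digits of $\log_\omega x$, and are zero if $x=0$. Each $\beta_j$ is a function of $\ell$ bits, so it has degree at most $\ell$.

The product $x_1\cdots x_k$ is determined by the $\ell+1$ integers $\sum_{i\in[k]}\beta_j(x_i)$, for $0\le j\le\ell$. Each of these has at most $\ell$ binary digits. So the product is a function of $r:=\ell(\ell+1)$ digits, and it has degree at most $r$ in them.

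Each digit is a symmetric function of the $k$ bits $\beta_j(x_1),\dots,\beta_j(x_k)$, for some $j$. Replace it by the probabilistic polynomial from Lemma~\ref{lem:aw} with $\eta:=k^{-48}/r$. The total error is at most $k^{-48}$. The total degree is at most
\[
r\cdot O\bigl(\sqrt{k\log k}\bigr)\cdot\ell=O\bigl(\sqrt k\log^{3.5}k\bigr),
\]
which is at most $k/48$ for large $k$.
\end{proof}

From now on we fix a power of two $k_0\ge64$ for which Claim~\ref{claim:base} holds, and set
\[
\lambda:=k_0^{48/k_0}>1.
\]

\subsection{Keeping track of the errors}

If we simply multiplied approximations of the two halves of a product, their errors would add up. We need them to multiply. So we keep the error terms and record their degrees, and we discard the terms of high degree only at the end.

\begin{definition}
A \emph{splitting} of a function $f$ is a random finite sequence of functions $(f_0,f_1,\dots)$ such that $f_j$ has degree at most $j$, and $\sum_jf_j=f$ always. We say that $f$ has \emph{cost at most $W$} if it has a splitting with
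\[
\sum_j\lambda^j\Pr[f_j(x)\ne0]\le W\qquad\text{for every }x.
\]
\end{definition}

\begin{claim}\label{claim:cost}
Let $f$ and $f'$ be functions on the same domain, with values in the same field, and with costs at most $W$ and $W'$.
\begin{enumerate}
\item $f+f'$ has cost at most $W+W'$.
\item $ff'$ has cost at most $WW'$.
\item If $A$ is affine and $B$ is linear over $\F_2$, then $B\circ f\circ A$ has cost at most $W$.
\item For every $e\ge0$, $f$ has a probabilistic polynomial with degree $e$ and error $W\lambda^{-e}$.
\end{enumerate}
\end{claim}

\begin{proof}
For (1), add the two splittings term by term.

For (2), sample the two splittings independently, and let the $j$-th term be $\sum_if_if'_{j-i}$. It has degree at most $j$. It is nonzero at $x$ with probability at most
\[
\sum_i\Pr[f_i(x)\ne0]\,\Pr[f'_{j-i}(x)\ne0].
\]
Multiply by $\lambda^j$ and sum over $j$.

For (3), use the terms $B\circ f_j\circ A$.

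For (4), take $\sum_{j\le e}f_j$. It differs from $f$ at $x$ only if $f_j(x)\ne0$ for some $j>e$. This has probability at most $W\lambda^{-e}$.
\end{proof}

By (1) and (3), a $k$-reduction of length $R$ from $\F_{2^\ell}$ to $\F_{2^{\ell'}}$ turns a cost bound $W$ for $\Pi_{k,\ell'}$ into a cost bound $RW$ for $\Pi_{k,\ell}$.

\begin{lemma}\label{lem:recursion}
Let $k\ge k_0$ be a power of two, and let $\ell\le k$. Then $\Pi_{k,\ell}$ has cost at most $\lambda^{k/8}/(16k^2)$.
\end{lemma}

\begin{proof}
We use induction on $k$. For $k=k_0$, let $\ell_0:=2\log k_0$, and let $\tilde\Pi$ be the probabilistic polynomial from Claim~\ref{claim:base}. Split $\Pi_{k_0,\ell_0}$ into $\tilde\Pi$ and $\Pi_{k_0,\ell_0}-\tilde\Pi$. The first has degree at most $k_0/48$. The second has degree at most $k_0$, and is nonzero at any given point with probability at most $k_0^{-48}$. So the cost is at most
\[
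\lambda^{k_0/48}+\lambda^{k_0}k_0^{-48}=k_0+1.
\]
For $\ell\le k_0$, Claim~\ref{claim:rs} gives a $k_0$-reduction of length at most $k_0^2$ from $\F_{2^\ell}$ to $\F_{2^{\ell_0}}$. Hence $\Pi_{k_0,\ell}$ has cost at most
\[
k_0^2(k_0+1)\le\frac{k_0^4}{16}=\frac{\lambda^{k_0/8}}{16k_0^2}.
\]

Now assume the lemma for $k$, and let $\ell\le2k$. Set $\ell':=2\log(2k)$, which is at most $k$. The function $\Pi_{2k,\ell'}$ is a product of two copies of $\Pi_{k,\ell'}$. Claim~\ref{claim:rs} gives a $2k$-reduction of length at most $4k^2$ from $\F_{2^\ell}$ to $\F_{2^{\ell'}}$. By Claim~\ref{claim:cost}, the cost of $\Pi_{2k,\ell}$ is at most
\[
4k^2\Bigl(\frac{\lambda^{k/8}}{16k^2}\Bigr)^2=\frac{\lambda^{2k/8}}{16(2k)^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:product}]
Let $b>0$ be small enough that every $k\ge1/b$ satisfies
\[
k\ge k_0,\qquad k\,2^{bk}\le2^k,\qquad k\,\lambda^{-k/4}\le2^{-bk}.
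\]
We may assume $L\le2^{bk}$, since otherwise the claimed error exceeds $1$.

Let $k'$ be the power of two in $[k,2k)$. We obtain $\Pi_{k,k}$ from $\Pi_{k',k}$ by fixing some factors to $1$. So by Lemma~\ref{lem:recursion}, $\Pi_{k,k}$ has cost at most $\lambda^{k'/8}\le\lambda^{k/4}$.

Since $kL\le2^k$, Claim~\ref{claim:rs} gives a $k$-reduction of length $kL$ from $\F_{2^L}$ to $\F_{2^k}$. Hence $\Pi_{k,L}$ has cost at most $kL\lambda^{k/4}$. By Claim~\ref{claim:cost}(4), it has a probabilistic polynomial with degree $k/2$ and error $kL\lambda^{-k/4}\le L\,2^{-bk}$.
\end{proof}

\end{document}
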